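\documentclass[a4paper,11pt]{article}
\usepackage[english]{babel}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\def\bR{\mathbb{R}}
\def\bZ{\mathbb{Z}}
\def\bB{\mathbb{B}}
\def\cA{\mathcal{A}}
\def\cD{\mathcal{D}}
\def\cF{\mathcal{F}}
\def\cI{\mathcal{I}}
\def\cL{\mathcal{L}}
\def\cN{\mathcal{N}}
\def\cR{\mathcal{R}}
\def\cT{\mathcal{T}}
\def\cX{\mathcal{X}}
\def\sQ{\mathsf{Q}}
\def\sK{\mathsf{K}}
\def\sD{\mathsf{D}}
\def\eps{\varepsilon}
\def\ph{\varphi}
\def\wt{\widetilde}
\def\oZ{\overline{Z}}
\DeclareMathOperator{\ord}{ord}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title{Condensate depletion and ground state energy to all orders\\ in the Gross-Pitaevskii regime}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
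We study $N$ bosons on the three dimensional unit torus, with a repulsive interaction whose scattering length is of order $N^{-1}$. For radial, compactly supported potentials in $L^3$ of arbitrary strength, we prove that the ground state energy and the fraction of particles outside the Bose-Einstein condensate have asymptotic expansions to all orders. The expansions contain only integer powers of $N^{-1}$, multiplied by polynomials in $\log N$.
\end{abstract}

\section{Introduction and main results}

Let $\Lambda=\bR^3/\bZ^3$. In the Gross-Pitaevskii regime, a gas of $N$ bosons in $\Lambda$ is described by the operator
\begin{equation}\label{eq:HN}
H_N=\sum_{j=1}^N-\Delta_{x_j}+\sum_{i<j}^N N^2V(N(x_i-x_j))
\end{equation}
on the space $L^2_s(\Lambda^N)$ of permutation symmetric functions. Throughout the paper, $V\in L^3(\bR^3)$ is non-negative, radial, compactly supported and not identically zero. Let $f=1-w$ be the solution of
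\begin{equation}\label{eq:scat}
(-2\Delta+V)f=0,\qquad f(x)\to1\quad\text{as }|x|\to\infty .
\end{equation}
For large $|x|$ we have $w(x)=a_0/|x|$, where $a_0=(8\pi)^{-1}\int Vf$ is the scattering length. We write $E_N$ for the ground state energy of (\ref{eq:HN}), $\ph_0\equiv1$ for the condensate wave function and $\cN_+=\sum_j(1-|\ph_0\rangle\langle\ph_0|)_j$ for the number of excitations. If $\gamma^{(1)}_N$ is the one-particle reduced density of a normalized $\psi_N$, then $1-\langle\ph_0,\gamma_N^{(1)}\ph_0\rangle=N^{-1}\langle\psi_N,\cN_+\psi_N\rangle$.

The leading order of $E_N$ and the existence of condensation go back to \cite{LY,LS}. For sufficiently weak $V$, Boccato, Brennecke, Cenatiempo and Schlein proved in \cite{BBCS1} that
\begin{equation}\label{eq:source}
|E_N-4\pi a_0N|\le C,\qquad 1-\langle\ph_0,\gamma_N^{(1)}\ph_0\rangle\le\frac{C(K+1)}N
\end{equation}
whenever $\langle\psi_N,H_N\psi_N\rangle\le4\pi a_0N+K$. They removed the smallness assumption in \cite{BBCS2}. Thus, for every $V$ as above,
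\begin{equation}\label{eq:opt}
\cN_+\le C(H_N-E_N+1).
\end{equation}
For extensions to trapped gases and to more general potentials, see \cite{NNRT,RT}.

The terms estimated in (\ref{eq:source}) were identified in \cite{BBCS3}. Let $\Lambda^*_+=2\pi\bZ^3\setminus\{0\}$ and $\omega(p)=(|p|^4+16\pi a_0p^2)^{1/2}$. There is a number $e_\Lambda$, independent of $V$, such that $E_N=4\pi a_0N+e_0+O(N^{-1/4})$, with
\begin{equation}\label{eq:e0}
e_0=-4\pi a_0+e_\Lambda a_0^2+\frac12\sum_{p\in\Lambda^*_+}\Big[\omega(p)-p^2-8\pi a_0+\frac{(8\pi a_0)^2}{2p^2}\Big].
\end{equation}
It is also shown in \cite{BBCS3} that the gap between the two lowest eigenvalues of $H_N$ converges to $\min_{\Lambda^*_+}\omega>4\pi^2$, and that the ground state satisfies
\begin{equation}\label{eq:d0}
1-\langle\ph_0,\gamma_N^{(1)}\ph_0\rangle=\frac{d_0}N+O(N^{-9/8}),\qquad d_0=\sum_{p\in\Lambda^*_+}\frac{p^2+8\pi a_0-\omega(p)}{2\omega(p)} .
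\end{equation}
Caraci, Olgiati, Saint Aubin and Schlein \cite{COSS} resolved one more term of the energy, which had been predicted by Wu \cite{Wu}:
\begin{equation}\label{eq:wu}
E_N=4\pi a_0N+e_0-64\pi\Big(\frac{4\pi}3-\sqrt3\Big)a_0^4\,\frac{\log N}N+o\Big(\frac{\log N}N\Big).
\end{equation}

Our main result replaces both bounds in (\ref{eq:source}) by complete asymptotic expansions.

\begin{theorem}\label{thm:main}
Let $V\in L^3(\bR^3)$ be non-negative, radial, compactly supported and not identically zero. There exist real polynomials $P_j,Q_j$, $j\ge1$, depending only on $V$, with the following property. For every $n\ge1$ and $\delta>0$ there is $C>0$ such that, for all large $N$,
\begin{equation}\label{eq:main1}
\Big|E_N-4\pi a_0N-e_0-\sum_{j=1}^n\frac{P_j(\log N)}{N^j}\Big|\le\frac C{N^{n+1-\delta}} .
\end{equation}
Moreover, if $K\ge0$ and $\psi_N\in L^2_s(\Lambda^N)$ is normalized with $\langle\psi_N,H_N\psi_N\rangle\le E_N+K$, then
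\begin{equation}\label{eq:main2}
\Big|1-\langle\ph_0,\gamma_N^{(1)}\ph_0\rangle-\frac{d_0}N-\sum_{j=1}^n\frac{Q_j(\log N)}{N^{j+1}}\Big|\le\frac C{N^{n+2-\delta}}+\frac{C(K+\sqrt K)}N .
\end{equation}
The constant $C$ does not depend on $K$.
\end{theorem}

{\it Remarks:}
\begin{itemize}
\item[1)] The assumptions on $V$ are those of \cite{BBCS1}, without smallness, and the theorem contains (\ref{eq:source}).
\item[2)] Comparison with (\ref{eq:wu}) gives $P_1(x)=-64\pi(4\pi/3-\sqrt3)a_0^4\,x+e_1$ for some $e_1\in\bR$. Already the case $n=1$ therefore shows that the remainder in (\ref{eq:wu}) equals $e_1/N+O(N^{-2+\delta})$.
\item[3)] For the ground state, $K=0$. The remainder in (\ref{eq:d0}) is then $Q_1(\log N)/N^2+O(N^{-3+\delta})$.
\item[4)] The coefficients arise recursively from problems that do not depend on $N$, namely few-body zero-energy scattering equations and linear equations on $\Lambda^k$. We do not evaluate the new coefficients in closed form. In particular, we do not derive the expression of $e_1$ through the three-body scattering hypervolume that is expected from \cite{BN,Tan}. Hard cores are not covered.
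\end{itemize}

In the mean-field regime, an expansion to all orders in $N^{-1}$ was obtained in \cite{BPS} by perturbing around the Bogoliubov Hamiltonian. This does not work for (\ref{eq:HN}), because the interaction inside a cluster of diameter $N^{-1}$ is not small, and clusters of arbitrarily many particles have to be taken into account. In the thermodynamic limit, which we do not consider, the energy is known to Lee-Huang-Yang precision \cite{YY,FS,BBCOS}, and the leading order of the depletion is the subject of the recent preprint \cite{OAI}.

To prove Theorem \ref{thm:main}, we construct approximate eigenvectors of arbitrary precision. We start from the ansatz
\begin{equation}\label{eq:ansatz}
\Psi(x_1,\dots,x_N)=\sum_\pi\prod_{B\in\pi}t_{|B|}(x_B),
\end{equation}
where $\pi$ runs over the partitions of $\{1,\dots,N\}$, $t_1=1$, and $t_k$ has mean zero in each variable for $k\ge2$. This is the coupled cluster ansatz of Coester and K\"ummel \cite{CK}. The resulting equations for the $t_k$ are the connected form of Lieb's hierarchy \cite{Li}.

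We solve these equations by alternating two corrections. The first inverts a few-body Schr\"odinger operator and improves the solution where some particles are at distance $N^{-1}$. The second inverts $\sum_i\omega(p_i)$ and improves it where all particles are far apart. The equation for $t_k$ involves $t_{k+1}$ and $t_{k+2}$, but after the first correction their only effect at leading order is to replace $\int V$ by $8\pi a_0$. The system is then triangular.

The form of the expansion comes from the fact that all steps preserve a class of functions with joint expansions in the ratios of all length scales. This class is introduced in Section \ref{sec:phg}, following Melrose \cite{Me}. In Section \ref{sec:cluster} we derive the equations, state their solvability in Proposition \ref{prop:main} and deduce the theorem. Here we use the results of \cite{BBCS3} to recognize the approximate eigenvalue as $E_N$. Proposition \ref{prop:main} is proved in Section \ref{sec:analysis}. The main analytic step is the expansion at infinity of zero-energy solutions for any number of particles. It follows the method of compound asymptotic expansions \cite{MNP}; for three bosons, such expansions were computed in \cite{Tan}.

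\section{Polyhomogeneous functions}\label{sec:phg}

We treat $\eps=1/N$ as a continuous parameter. Each function is considered for $0<\eps\le\eps_0$, where $\eps_0$ may depend on the function. We write $\zeta=x/\eps$, $x_{ij}=x_i-x_j$ and $\zeta_{ij}=\zeta_i-\zeta_j$. The number $\delta>0$ is arbitrarily small and may change from line to line. Constants in $\lesssim$ may depend on it.

Let $\pi$ be a partition of $[k]=\{1,\dots,k\}$ with $|\pi|$ blocks. We write $i\sim_\pi j$ if $i,j$ lie in the same block, $\pi'\le\pi$ if $\pi'$ is finer than $\pi$, and $o$ for the partition into singletons. We set
\[
Y_\pi=\{x\in\Lambda^k:x_i=x_j\text{ if }i\sim_\pi j\},\qquad Z_\pi=\Big\{z\in\bR^{3k}:\sum_{i\in B}z_i=0\text{ for all }B\in\pi\Big\}.
\]
We use two kinds of manifolds with corners $M$, each with a small parameter $\sigma$.
\begin{itemize}
\item $M_k$ is obtained from $[0,\eps_0]\times\Lambda^k$ by blowing up the sets $\{0\}\times Y_\pi$, $\pi\ne o$, in order of increasing dimension. Here $\sigma=\eps$.
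\item For $\pi_*\ne o$, the space $\oZ_{\pi_*}$ is obtained in the same way from the radial compactification of $Z_{\pi_*}$, by blowing up the boundaries of the collision planes $Z_{\pi_*}\ominus Z_\pi$, $o<\pi<\pi_*$. The variable is called $\zeta$, and $\sigma=\langle\zeta\rangle^{-1}$. Only pairs $i\sim_{\pi_*}j$ are considered on this space.
\end{itemize}
The second space is the many-body compactification of \cite{Va,Ko}. The first is locally of the same type, through the map $(\eps,x)\mapsto(1,x)/\eps$. We need the following facts from \cite{Ko}.
\begin{itemize}
\item[(G1)] The boundary hypersurfaces (faces) $\partial_\pi M$ at $\sigma=0$ are labelled by all partitions for $M_k$, and by $\pi<\pi_*$ for $\oZ_{\pi_*}$. Two faces meet only if their partitions are comparable. The interior of $\partial_\pi M$ consists of the limits of $\zeta=y/\sigma+z$ as $\sigma\to0$. Here $z\in Z_\pi$, and $y$ is a point of $Y_\pi$, respectively a unit vector of $Z_{\pi_*}\ominus Z_\pi$, which lies on no smaller collision plane. We call such $y$ regular. The coordinates $(y,z)$ identify $\partial_\pi M$ with a product $X\times\oZ_\pi$. Together with a defining function $\rho_\pi$ of the face, they give a product neighbourhood of it.
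\item[(G2)] We have $\sigma\asymp\prod_\pi\rho_\pi$ and $\langle\zeta_{ij}\rangle^{-1}\asymp\prod_{\pi:\,i\not\sim_\pi j}\rho_\pi$. In particular, $\rho_o\asymp\max\langle\zeta_{ij}\rangle^{-1}$.
\item[(G3)] For a partition $\kappa$, the region where $\zeta_{ij}$ is finite for all $i\sim_\kappa j$ is locally the product of $Z_\kappa$ with a space of the same kind for the centres of the blocks.
\item[(G4)] Forgetting $x_{k+1}$ defines a b-fibration $M_{k+1}\to M_k$. It maps $\partial_\pi M_{k+1}$ onto the face of the restriction of $\pi$ to $[k]$.
\end{itemize}
For orientation, we describe coordinates on $M_k$ near the corner of a chain $\pi_1<\dots<\pi_m$. Split $x$ into its components in $Z_{\pi_1},Z_{\pi_2}\ominus Z_{\pi_1},\dots,Z_{\pi_m}\ominus Z_{\pi_{m-1}},Y_{\pi_m}$. Let $r_1=\eps$, $r_{m+1}=1$, and let $r_j$ be the length of the $j$-th component for $2\le j\le m$. The coordinates are the ratios $\rho_{\pi_j}=r_j/r_{j+1}$, the directions of these components, the first component divided by $\eps$, and the last component. We write $X_k=\partial_oM_k$. This is $\Lambda^k$ blown up along all $Y_\pi$, $\pi\neq o$.

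Consider a chart $(\rho_1,\dots,\rho_m,\vartheta)\in[0,1)^m\times\bR^l$ of a manifold with corners. A function $F$, smooth in the interior, is \emph{polyhomogeneous} if there are $j_0\in\bZ$ and integers $\nu(J)$ such that, locally,
\begin{equation}\label{eq:phg}
\Big|D\prod_{i\in I}\prod_{j=j_0}^J(\rho_i\partial_{\rho_i}-j)^{\nu(J)}F\Big|\le C_{D,J}\prod_{i\in I}\rho_i^{J+1/2}\prod_{i\notin I}\rho_i^{j_0-1/2}
\end{equation}
for all $J\geq j_0$, all $I\subset[m]$ and all products $D$ of the vector fields $\rho_i\partial_{\rho_i}$, $\partial_\vartheta$. This is the usual notion \cite{Me,Gr}, restricted to integer exponents. It means that $F$ has a joint expansion in the functions $\rho_i^j(\log\rho_i)^l$, with finitely many $l$ for each $j$. Melrose's pull-back and push-forward theorems \cite{Me} state that b-fibrations map polyhomogeneous functions and b-densities continuously to polyhomogeneous ones. For the push-forward, integrability is required at faces that are not mapped to the boundary. There are no such faces in (G4). The exponents remain integers, since $\eps$ vanishes simply on all faces.

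Because $V$ is not smooth, we cannot require smoothness in those $\zeta_{ij}$ that are bounded. In the region (G3), we call a measurable $F$ \emph{$\kappa$-regular} if, for almost every fixed $z\in Z_\kappa$, it satisfies (\ref{eq:phg}) in the remaining variables, with $j_0,\nu$ and the constants independent of $z$. If $\kappa\le\kappa'$ and both notions make sense near a point, then $\kappa$-regularity implies $\kappa'$-regularity. For $\ell>0$, the open sets
\[
O_\kappa=\{|\zeta_{ij}|<k\ell\text{ if }i\sim_\kappa j,\quad\ell<|\zeta_{ij}|\le\infty\text{ otherwise}\}
\]
cover $M$. We say that $F\in\cA(M)$ if, for some $\ell$ and all $\kappa$, $F$ is $\kappa$-regular on compact subsets of $O_\kappa$. For fixed $\ell,j_0,\nu$ these functions form a Fr\'echet space, which grows with $\ell$. On $X_k$, the symbol $\cA$ denotes the ordinary polyhomogeneous functions.

Let $V$ be supported in $|\zeta|\le\ell_0$. We always take $\ell>2\ell_0$, and we define
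\[
\wt V=V+\mathbf 1_{|\zeta|\le2\ell_0}\,(|\cdot|^{-2}*V),\qquad W=1+\sum_{i<j}\wt V(\zeta_{ij}).
\]
The second term of $\wt V$ lies in $L^p$ for all $p<\infty$. Hence
\begin{equation}\label{eq:Vt}
\wt V\in L^3,\qquad|\cdot|^{-1}*\wt V\lesssim1,\qquad|\cdot|^{-2}*\wt V\lesssim1+\wt V .
\end{equation}
On $O_\kappa$, the potentials and $W$ depend only on $z\in Z_\kappa$, so $V(\zeta_{ij})\in W\cA$. We denote by $\cD(M)$ the space of $u\in\cA(M)$ whose distributional derivatives $\nabla_\zeta u$, $\Delta_\zeta u$ lie in $W\cA(M)$. It contains the ordinary polyhomogeneous functions and is stable under multiplication by them.

For $F\in W\cA$, the \emph{order} $\ord_\pi F$ is the lowest power in the expansion of $F/W$ at $\partial_\pi M$. We call $F$ \emph{flat} if all its orders are infinite. We have $\ord_\pi F\ge m$ if and only if $F=O(\sigma^{m-1/2})$ along $\zeta=y/\sigma+z$, for regular $y$ and almost all $z$. In that case, we denote by $[F]_{\pi,m}$ the term $\sigma^mP(\log\sigma)$ of the expansion. The orders give the global bound
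\begin{equation}\label{eq:global}
|F|\lesssim W\sigma^{-\delta}\prod_\pi\rho_\pi^{\ord_\pi F},
\end{equation}
without the factor $W$ if $F\in\cA$. Products, and pull-backs under (G4), preserve $\cA$. Orders add under products, and the order of a pull-back at $\pi$ is at least the order at the restricted partition. The other properties we need are collected in the next lemma.

\begin{lemma}\label{lm:calc}
\begin{itemize}
\item[i)] The coefficients of $[F]_{\pi,m}$ are polyhomogeneous functions of $y\in X$ with values in $W\cA(\oZ_\pi)$. Their order at an adjacent face $\pi'$ is at least $\ord_{\pi'}F-m$. Conversely, such a term can be extended to $M$, with the corresponding orders at adjacent faces and vanishing near all other faces. The extension lies in $\cD(M)$ if the values lie in $\cD(\oZ_\pi)$.
\item[ii)] If $u_n\in\cD$ have a common $\ell$ and all orders of $u_n$ are at least $n$, there is $u\in\cD$ such that all orders of $u-\sum_{j<n}u_j$ are at least $n$, for every $n$.
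\item[iii)] For $u\in\cD$ we have $\ord_\pi\Delta_\zeta u\ge\ord_\pi u$ and $\ord_o\Delta_\zeta u\ge\ord_ou+2$.
\item[iv)] Integration over $x_{k+1}$ maps $\cA,W\cA,\cD$ on $M_{k+1}$ to the same spaces on $M_k$, and
\begin{equation}\label{eq:push}
\ord_\pi\int F\,dx_{k+1}\ge\min\Big\{\ord_{\pi^+}F,\ 3+\min_{B\in\pi}\ord_{\pi^B}F\Big\}.
\end{equation}
Here $\pi^+$ has $k+1$ as a singleton, while $\pi^B$ adds $k+1$ to the block $B$. If $\ord_oF\ge m$ and $\ord_{o^B}F\ge m-2$ for all $B$, then $[\int F]_{o,m}=\int[F]_{o,m}$.
\item[v)] If $F\in\cA(X_{k+l})$ is integrable in its last $l$ variables whenever the first $k$ are distinct, then its integral lies in $\cA(X_k)$.
\item[vi)] Let $F_j\in\cA(X_k)$. Suppose that, for every $m$, we have $F-\sum_{j\le l}F_j\in C^m(\Lambda^k)$ for all large $l$. Then $F\in\cA(X_k)$.
\end{itemize}
\end{lemma}

\begin{proof}
The first part of i) is the joint expansion, read in the product neighbourhood of (G1). To extend a term, we regard it as a function of $(\sigma,y,z)$ and multiply it by a smooth cutoff supported in this neighbourhood. Part ii) is Borel's construction: we take $\sum_n\chi(\sigma/\sigma_n)u_n$, with a cutoff $\chi$ and with $\sigma_n\to0$ fast enough. For iii), write $\Delta_\zeta$ near the interior of $\partial_\pi M$ as $\Delta_z$ plus the Laplacian along the collision plane. The latter raises the order by two. The former is absent for $\pi=o$, and otherwise acts on the expansion term by term, in the sense of distributions.

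To show iv), let $F$ have parameter $\ell$, and fix a point of $O_\kappa\subset M_k$, where $O_\kappa$ is defined with $2\ell$. On the fibre above it, the last particle is within distance $\ell\eps$ of at most one block of $\kappa$. After a smooth partition of unity, we may therefore assume that $F$ is $\kappa^+$-regular or $\kappa^B$-regular. In the first case we apply the push-forward theorem for fixed $z$. This gives (\ref{eq:push}), because $\eps^{-1}d\eps\,dx$ is $\prod_\pi\rho_\pi^{3(k-|\pi|)}$ times a positive b-density on $M_k$. In the second case we keep the old centre of $B$ as a coordinate. The integral is then $\eps^3$ times an integral over a bounded set of inner variables, and this preserves (\ref{eq:phg}), also with the integrable weight $\wt V(\zeta_{i,k+1})$. The statement for $\cD$ follows since derivatives commute with the integral.

For the last claim of iv), subtract from $F$ the extension of $[F]_{o,m}$. By (\ref{eq:push}), the integral of the difference has order at least $m+1$ at $o$. The coefficients of $[F]_{o,m}$ are $O(|x_{k+1}-x_i|^{-2-\delta})$, so the cutoff in the extension changes the integral only by $O(\eps^{m+1-\delta})$.

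For v), extend $F$ to $M_{k+l}$ by a cutoff, apply iv), and let $\eps\to0$ using dominated convergence.

In vi), fix $J$. For large $j$, the function $F_j$ is in $C^{J+1}(\Lambda^k)$. It then has no negative powers, and no logarithms up to order $J$. Hence all partial sums satisfy (\ref{eq:phg}) with the same $j_0\le0$ and $\nu(J)\ge1$. For given $D$, Taylor's formula gives (\ref{eq:phg}) for the remainder, once $l$ is large enough.
\end{proof}

\section{The cluster equations}\label{sec:cluster}

For sequences $F=(F_k)_{k\ge0}$, $G=(G_k)_{k\ge0}$ of symmetric functions on $\Lambda^k$, we define
\[
(F\star G)(x_I)=\sum_{J\subset I}F(x_J)G(x_{I\setminus J}),\qquad(\sK F)_k=kF_k .
\]
We omit the index $k$ when the variables are displayed. Let $p_l$ denote integration over $x_l$, and $q_l=1-p_l$. Let $\sQ$ be the product of $q_1\cdots q_k$ with the average over permutations and simultaneous translations.

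Let $t_0=0$, $t_1=1$ and, for $k\ge2$, let $t_k=\sQ t_k$ be real and bounded, with $\Delta t_k\in L^2$. We put $\phi=\exp_\star t$. Then $\phi_N$ is the function $\Psi$ of (\ref{eq:ansatz}), and $\int\phi_k\,dx_k=\phi_{k-1}$. With $v(x)=\eps^{-2}V(x/\eps)$, we define
\begin{equation}\label{eq:defs}
\begin{split}
\Xi(y,y';x_I)&=\sum_{J\subset I}t(y,x_J)\,t(y',x_{I\setminus J}),\qquad\Gamma(y,y';x_I)=t(y,y',x_I)+\Xi(y,y';x_I),\\
\Theta(y;x_I)&=\int v(y-y')\Gamma(y,y';x_I)\,dy',\\
A(x_I)&=\sum_{i\in I}\Theta(x_i;x_{I\setminus i}),\qquad C(x_I)=\int\Theta(y;x_I)\,dy .
\end{split}
\end{equation}
We also set $\sD F=\sK F+(\sK t)\star F$ and
\begin{equation}\label{eq:I}
\cI=(N-\sD)A+\tfrac12(N-\sD)(N-1-\sD)C,\qquad E=\cI_0=\tfrac12N(N-1)\int v\,(1+t_2).
\end{equation}
To access the depletion we will perturb $H_N$ by $\lambda\cN_+$. For $k\ge2$, the \emph{residual} is
\begin{equation}\label{eq:R}
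\cR_k=-\Delta t_k+\sum_{i<j}^kv(x_{ij})\,\Gamma(x_i,x_j;x_{[k]\setminus\{i,j\}})+\cI_k+\lambda kt_k .
\end{equation}
It depends only on $t_2,\dots,t_{k+2}$. We put $\cR_0=0$ and $\cR_1=\cI_1$. The cluster equations are $\cR=0$.

\begin{lemma}\label{lm:id}
We have $\cR_1=0$ and $\sQ\cR_k=\cR_k$. If $N$ is an integer, then
\[
(H_N+\lambda\cN_+-E)\Psi=(\cR\star\phi)_N .
\]
\end{lemma}

\begin{proof}
Let $N$ be an integer and $k\le N$. Integrating $H_N\Psi$ over $x_{k+1},\dots,x_N$ gives
\[
\Big(-\Delta+\sum_{i<j}^kv(x_{ij})\Big)\phi_k+(N-k)\sum_{i=1}^k\int v(x_i-y)\phi_{k+1}\,dy+\binom{N-k}2\int v(y-y')\phi_{k+2}\,dy\,dy'.
\]
We have $\phi(y,y',\cdot)=\Gamma(y,y';\cdot)\star\phi$ and $\Delta\phi=(\Delta t)\star\phi$. Since $\sK$ is a derivation, $\sK(F\star\phi)=(\sD F)\star\phi$. Finally, $\cN_+$ multiplies each summand of (\ref{eq:ansatz}) by the number of points that are not singletons. Hence the $k$-th marginal of $(H_N+\lambda\cN_+-E)\Psi$ is $(\cR\star\phi)_k$. The case $k=N$ is the claimed identity.

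It also follows that $\int(\cR\star\phi)_k\,dx_k=(\cR\star\phi)_{k-1}$, which means
\[
\sum_{I\ni k}\phi(x_{[k]\setminus I})\int\cR(x_I)\,dx_k=0 .
\]
By induction, $\int\cR_k\,dx_k=0$ for $1\le k\le N$. This argument applies to any fixed $v$ and $t$, and $\cR_k$ is then a polynomial in $N$. So the conclusion holds for all real $N$. Symmetry and translation invariance are clear, and they give $\cR_1=0$.
\end{proof}

If the particles form $|\pi|$ well separated clusters, we expect $t_k$ to be of size $\eps^{|\pi|-1}$. We therefore define
\[
\cT_k^{n,m}=\{F\in\cA(M_k):\ \ord_oF\ge k-1+n,\quad\ord_\pi F\ge|\pi|-1+m\text{ for }\pi\ne o\}
\]
and $\cT^n_k=\cT_k^{n,n}$. For sequences, $F\in\cT^{n,m}$ means that $F_k\in\cT_k^{n,m}$ for all $k\ge2$. We call a sequence $t$ as above \emph{admissible} if $t_k\in\cD(M_k)\cap\cT^0_k$ for all $k\ge2$.

Every $F\in W\cT_k^{n,n-2}$ satisfies
\begin{equation}\label{eq:tree}
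|F|\lesssim\eps^{n-\delta}\sum_T\sum_{e\in T}\frac{1+\wt V(x_e/\eps)}{(\eps+|x_e|)^2}\prod_{e'\in T}\frac\eps{\eps+|x_{e'}|},
\end{equation}
where $T$ runs over the trees on $[k]$ and $x_e=x_{ij}$ for an edge $e=ij$. Indeed, near any point of $M_k$ the small $\rho_\pi$ belong to a chain of partitions. We choose a tree with exactly $k-|\pi|$ edges inside the blocks of each $\pi$ in the chain. It has an edge $e$ that lies inside a block of each $\pi\ne o$ in the chain. If $\zeta_{ij}$ is bounded near the point, we can arrange that $e=ij$. Now (\ref{eq:tree}) follows from (\ref{eq:global}) and (G2). For $F\in\cT^n_k$ the same bound holds without the first fraction. In particular,
\begin{equation}\label{eq:L2}
\|F\|_2\lesssim\eps^{k+n-3-\delta}\quad\text{for }F\in W\cT_k^{n,n-2},\qquad\|F\|_2\lesssim\eps^{k+n-1-\delta}\quad\text{for }F\in\cT_k^n .
\end{equation}

The leading part of $t_2$ will be $\eps s(x_1-x_2)$, where $s$ has mean zero and Fourier coefficients
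\begin{equation}\label{eq:s}
\widehat s(p)=\frac{\omega(p)-p^2}{8\pi a_0}-1\in(-1,0),\qquad\text{so that}\qquad2p^2\widehat s+8\pi a_0(1+\widehat s\,)^2=0\quad\text{on }\Lambda^*_+ .
\end{equation}
For large $|p|$, $\widehat s$ is a power series in $|p|^{-2}$, starting with $-4\pi a_0/p^2$. The Fourier series with coefficients $|p|^{-2j}$ is smooth away from the origin, and near the origin it is a multiple of $|x|^{2j-3}$ plus a smooth function. By Lemma \ref{lm:calc} vi), $s(x_1-x_2)\in\cA(X_2)$. Moreover,
\begin{equation}\label{eq:s0}
s(x)=-\frac{a_0}{|x|}+s_0+O(|x|),\qquad s_0=c_\Lambda a_0+\sum_{p\in\Lambda_+^*}\Big[\widehat s(p)+\frac{4\pi a_0}{p^2}\Big],
\end{equation}
where $c_\Lambda=\lim_{x\to0}\big(|x|^{-1}-4\pi\sum_{p\in\Lambda^*_+}e^{ip\cdot x}/p^2\big)$ does not depend on $V$.

\begin{prop}\label{prop:main}
Let $\lambda=0$, or $\lambda=\eps^J$ with an integer $J\ge2$. For every admissible $t$, we have $\cR\in W\cT^{0,-2}$, and $E$ is a polyhomogeneous function of $\eps$. For every $n\ge2$ there is an admissible $t$ such that
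\[
\cR\in W\cT^{n,n-2},\qquad\|\eps^{-1}t_2-s\|_2\to0,\qquad E=4\pi a_0(N-1+s_0)+o(1).
\]
\end{prop}

We postpone the proof to Section \ref{sec:analysis} and first show how the proposition implies our main result.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix an integer $L>10$. Take $t$ from Proposition \ref{prop:main} with $n=L$, and replace $t_k$ by zero for $k>L$. The sequence stays admissible. Neither $E$ nor $\cR_k$, $k\le L-2$, changes, and $\cR_k=0$ for $k>4L$. From (\ref{eq:L2}) we obtain
\begin{equation}\label{eq:small}
N^{k/2}\|\cR_k\|_2\lesssim\eps^{L/2-4}\quad(k\ge2),\qquad N^{k/2}\|t_k\|_2\lesssim\eps^{1/3}\quad(k\ge3).
\end{equation}

{\it Step 1: an approximate eigenvector.} Let $U_N$ be the isometry of \cite{LNSS} from $L^2_s(\Lambda^N)$ into the Fock space over $\ph_0^\perp$, whose vacuum we denote by $\Omega$. It sends $\sum_{I\subset[N]}F(x_I)$ to $\big(\binom Nl^{1/2}F_l\big)_l$, if each $F_l$ has mean zero in every variable. We define
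\[
a^*[F]=\sum_k\frac{N^{k/2}}{k!}\int F_k(x_1,\dots,x_k)\,a^*_{x_1}\cdots a^*_{x_k}\,dx,
\]
so that $a^*[F\star G]=a^*[F]\,a^*[G]$. Let $S_2$ and $S'$ be the operators associated in this way with $t_2$ and with $(t_k)_{k\ge3}$. By Lemma \ref{lm:id},
\[
U_N\Psi=c(\cN_+)e^{S'}e^{S_2}\Omega,\qquad U_N(H_N+\lambda\cN_+-E)\Psi=c(\cN_+)\,a^*[\cR]\,e^{S'}e^{S_2}\Omega,
\]
where $c(l)^2=N^{-l}N(N-1)\cdots(N-l+1)\le1$.

Since $Nt_2\to s$ in $L^2$ and $\sup|\widehat s\,|<1$, there is $\mu>1$ such that
\[
\|\mu^{\cN_+}e^{S_2}\Omega\|^2=\prod_{p\in\Lambda^*_+}\big(1-\mu^4|N\widehat t_2(p)|^2\big)^{-1/2}\le C .
\]
Let $\Pi_m=\mathbf 1(\cN_+\le m)$ and $m=\lfloor(\log N)^2\rfloor$. By (\ref{eq:small}),
\[
\|\Pi_{m+2}\,\mu^{\cN_+}S'\mu^{-\cN_+}\|\lesssim m^{L/2}\eps^{1/3}\to0 .
\]
As $S'$ only creates particles, it follows that $\|\Pi_{m+2}\,\mu^{\cN_+}e^{S'}e^{S_2}\Omega\|\le C$. Using (\ref{eq:small}) again, we find
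\[
\|\Pi_m(H_N+\lambda\cN_+-E)\Psi\|\lesssim\eps^{L/2-5}.
\]
The commutator $[H_N,\Pi_m]$ involves only those parts of the interaction that change $\cN_+$, and they change it by at most two. Each of them contains a factor $v(x_{ij})p_i$ or its adjoint, of norm $\|v\|_2\lesssim N^{1/2}$. Hence $\|[H_N,\Pi_m]\Psi\|\lesssim N^3\mu^{-m}$, which decays faster than any power of $N$. The vacuum component gives $\|\Pi_m\Psi\|\ge1$. We conclude that
\begin{equation}\label{eq:dist}
\operatorname{dist}\big(E,\operatorname{spec}(H_N+\lambda\cN_+)\big)\lesssim\eps^{L/2-5}.
\end{equation}

{\it Step 2: the energy.} Comparing Proposition \ref{prop:main} and (\ref{eq:s0}) with (\ref{eq:e0}), we obtain
\[
E-E_N\to(4\pi c_\Lambda-e_\Lambda)a_0^2 .
\]
Apply this first with $\lambda=0$ and with a potential so weak that the limit is less than one in absolute value. By (\ref{eq:dist}) and the spectral gap, the limit must vanish. Thus $e_\Lambda=4\pi c_\Lambda$, and $E-E_N\to0$ for every $V$.

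Let $E_N(\lambda)$ be the lowest eigenvalue of $H_N+\lambda\cN_+$. Since $\|\lambda\cN_+\|\le\eps$, the gap and (\ref{eq:dist}) give $|E_N(\lambda)-E|\lesssim\eps^{L/2-5}$. Here $E$ is polyhomogeneous and $L$ is arbitrary. Asymptotic expansions in the functions $\eps^j(\log\eps)^l$ are unique. Therefore $E_N$ and each $E_N(\eps^J)$ have complete expansions of this form, with $j\in\bZ$ and finitely many $l$ for each $j$. Together with (\ref{eq:e0}), this proves (\ref{eq:main1}).

{\it Step 3: the depletion.} Let $\Phi_N$ be the normalized ground state of $H_N$. The gap and second order perturbation theory give
\[
\big|E_N(\lambda)-E_N-\lambda\langle\Phi_N,\cN_+\Phi_N\rangle\big|\le C\lambda^2N^2 .
\]
With $\lambda=\eps^J$, this reads
\[
\langle\Phi_N,\cN_+\Phi_N\rangle=\eps^{-J}\big(E_N(\eps^J)-E_N\big)+O(\eps^{J-2}).
\]
As $J$ is arbitrary, the left side has a complete expansion. By (\ref{eq:d0}), it starts with $d_0$. This is (\ref{eq:main2}) for $K=0$.

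In general, write $\psi_N=\alpha\Phi_N+\xi$ with $\xi\perp\Phi_N$. Then $\langle\xi,(H_N-E_N)\xi\rangle\le K$ and $1-|\alpha|^2=\|\xi\|^2\le CK$. By (\ref{eq:opt}), $\langle\xi,\cN_+\xi\rangle\le CK$. Cauchy-Schwarz now gives
\[
|\langle\psi_N,\cN_+\psi_N\rangle-\langle\Phi_N,\cN_+\Phi_N\rangle|\le C(K+\sqrt K),
\]
and (\ref{eq:main2}) follows.
\end{proof}

\section{Analysis of the cluster equations}\label{sec:analysis}

This section contains the proof of Proposition \ref{prop:main}. We first invert the two linear operators needed for the corrections. Then we study how the residual reacts to a change of $t$.

\subsection{Preliminary results}

By a \emph{Green kernel} we mean a function on $\Lambda^k\times\Lambda^k$ which is smooth for $x\ne x'$, polyhomogeneous in polar coordinates around $x=x'$, and $O(|x-x'|^{2-3k})$. Examples are the kernel of $(1-\Delta)^{-1}$, the kernel of $(-\Delta)^{-1}$ on functions of mean zero, and the Newtonian kernel multiplied by a cutoff. For such a kernel $G$,
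\begin{equation}\label{eq:avg}
|GF(x)|\lesssim\int_0^1\varrho\,\langle|F|\rangle_{x,\varrho}\,d\varrho,
\end{equation}
where $\langle\cdot\rangle_{x,\varrho}$ is the average over $\{x':|x_i'-x_i|\le\varrho\text{ for all }i\}$. The edge variables of a tree are independent. For a product over these edges, the average is therefore bounded by a constant times the product of the averages over three dimensional balls of radius $2\varrho$. For $0\leq\alpha<3$ and $\eps\ge0$, the average of $(\eps+|x_e|)^{-\alpha}$ is at most $C(\eps+\varrho+|x_e|)^{-\alpha}$. For $\alpha=3$ and $\eps>0$ there is an additional factor $|\log\eps|$.

We write
\[
\cX^m_k=\{F\in\cA(X_k):\ \ord_\pi F\ge|\pi|-k+m\text{ for all }\pi\ne o\}.
\]
By Lemma \ref{lm:calc} i), this is the space of coefficients of $[F]_{o,k-1+n}$ for $F\in\cT_k^{n,n+m}$.

\begin{lemma}\label{lm:green}
Let $G$ be a Green kernel.
\begin{itemize}
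\item[i)] If $F\in\cA(X_k)$ has all orders at least $-2$, then $GF\in\cA(X_k)$ has non-negative orders.
\item[ii)] Let $-\Delta u=F$ in the sense of distributions on $Z_{\pi_*}\setminus\{0\}$. If $F$ is locally polyhomogeneous on the blow-up along the collision planes, with orders at least $-2$, then so is $u$, with non-negative orders.
\item[iii)] $G$ maps $\cX_k^{-1}$ into $\cX_k^1$.
\end{itemize}
\end{lemma}

\begin{proof}
The set $x=x'$ is one of the sets $Y_\pi$ in $\Lambda^{2k}$, so $G\in\cA(X_{2k})$. By Lemma \ref{lm:calc} v), $GF\in\cA(X_k)$ for every integrable $F\in\cA(X_k)$. In i) we have $|F|\lesssim\sum|x_{ij}|^{-2-\delta}$, and (\ref{eq:avg}) gives $|GF|\lesssim\sum|x_{ij}|^{-\delta}$.

For ii), extend $u$ and $F$ so that they do not depend on the centres of the blocks of $\pi_*$. After scaling, we may view them as functions on an open subset of $\Lambda^k$, close to a regular point of $Y_{\pi_*}$. Locally, $u$ differs from the Newtonian potential of a cutoff of $F$ by a smooth function. So i) applies.

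In iii), the argument for (\ref{eq:tree}) gives
\[
|F|\lesssim\sum_T\sum_{e\in T}|x_e|^{-1-\delta}\prod_{e'\in T}|x_{e'}|^{-1},
\]
which is integrable. Let $\pi\ne o$ and $x=y+\tau z$, where $y\in Y_\pi$ is regular and $z\in Z_\pi$ has distinct entries within each block. A tree has at most $k-|\pi|$ edges inside the blocks. Hence, as $\tau\to0$,
\[
|GF(x)|\lesssim\int_0^1\varrho\,(\tau+\varrho)^{-1-\delta-(k-|\pi|)}\,d\varrho\lesssim\tau^{|\pi|-k+1-\delta}.\qedhere
\]
\end{proof}

\subsection{Analysis of the few-body operator}

On $M=\oZ_{\pi_*}$ we consider $\cL=-\Delta_\zeta+\sum V(\zeta_{ij})$. On $M=M_k$ we add $\eps^2$, so that $\cL=\eps^2(1-\Delta_x+\sum v(x_{ij}))$. Since $V\ge0$, Kato's inequality gives $-\Delta_\zeta|u|\le|\cL u|$. Let $B'\Subset B$ be concentric balls of fixed radii in the variable $\zeta$. Then
\begin{equation}\label{eq:local}
\sup_{B'}\Big(|u|+\frac{|\nabla u|+|\Delta u|}W\Big)\lesssim\|u\|_{L^1(B)}+\sup_B\frac{|\cL u|}W,
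\end{equation}
uniformly in the centre. The bound on $u$ follows from Kato's inequality, because the Newtonian potential of $W\mathbf 1_B$ is bounded by (\ref{eq:Vt}). The equation then bounds $\Delta u$, and the last estimate in (\ref{eq:Vt}) bounds $\nabla u$.

Let $\cA^n$ be the space of functions in $\cA$ with all orders at least $n$, and let $\cF^n=\rho_o^2W\cA^n$. By Lemma \ref{lm:calc} iii), $\cL$ lowers no order, and it raises the order at $o$ by two. So it maps $\cD\cap\cA^n$ into $\cF^n$.

\begin{prop}\label{prop:few}
\begin{itemize}
\item[i)] Let $M=M_k$ or $M=\oZ_{\pi_*}$, $n\in\bZ$ and $F\in\cF^n$. There is $u\in\cD\cap\cA^n$ such that $\cL u-F$ is flat. If $\ord_oF\ge n+3$, we can arrange that $\ord_ou\ge n+1$.
\item[ii)] Let $M=\oZ_{\pi_*}$ and $F\in\cF^1$. There is a unique $u\in\cD\cap\cA^1$ with $\cL u=F$.
\end{itemize}
In both cases, $u$ has the same parameter $\ell$ as $F$, and its parameter $\nu$ depends only on that of $F$. The map $F\mapsto u$ in ii) is continuous between the corresponding Fr\'echet spaces.
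\end{prop}

\begin{proof}
We first prove i) for $M$, assuming ii) for all $\oZ_\pi$ such that $\pi\ne o$ labels a face of $M$. Then we deduce ii) from i) for the same $M$. Induction on $\dim Z_{\pi_*}$ gives both statements for all $\oZ_{\pi_*}$, and finally i) for $M_k$. For $\dim Z_{\pi_*}=3$ the assumption is empty.

{\it Proof of i).} By Lemma \ref{lm:calc} ii), it suffices to find $u\in\cD\cap\cA^n$ with $F-\cL u\in\cF^{n+1}$, and to iterate. We remove the leading terms of $F$ one face at a time.

We begin with the face $o$. The coefficients of $[F]_{o,n+2}$ have orders at least $-2$. If $M=M_k$, we put $u_o=\eps^{-2}(1-\Delta_x)^{-1}[F]_{o,n+2}$. By Lemma \ref{lm:green} i), its coefficients have non-negative orders.

If $M=\oZ_{\pi_*}$, let $d=\dim Z_{\pi_*}$, $R=|\zeta|$ and $\tau=\log R$. We have
\[
-\Delta(R^{-n}g)=R^{-n-2}\big[-\Delta_{S^{d-1}}-n(n+2-d)+(2n+2-d)\partial_\tau-\partial_\tau^2\big]g .
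\]
For $1<p<3/2$, the bracket maps polynomials in $\tau$ with coefficients in $W^{2,p}(S^{d-1})$ onto polynomials with coefficients in $L^p(S^{d-1})$. On the complement of the finite dimensional kernel of $-\Delta_{S^{d-1}}-n(n+2-d)$, this holds because $\partial_\tau$ is nilpotent. On the kernel we solve an ordinary differential equation, raising the degree by at most two. So there is $u_o=R^{-n}g$ with $-\Delta u_o=[F]_{o,n+2}$, where $\sigma$ is replaced by $R^{-1}$. By Lemma \ref{lm:green} ii), applied at several values of $R$, the coefficients of $g$ are polyhomogeneous with non-negative orders.

In both cases the extension of $u_o$ lies in $\cD\cap\cA^n$. Subtracting its image under $\cL$ from $F$, we achieve $\ord_oF\ge n+3$. If this held from the start, we omit the step.

We now treat the faces $\pi\ne o$, finer partitions first. When we reach $\pi$, the current error $F\in\cF^n$ has order at least $n+1$ at all $\pi'<\pi$, and at least $n+3$ at $o$. The coefficients of $[F]_{\pi,n}$ are therefore polyhomogeneous functions of $y\in X$, of non-negative orders, with values in $\cF^1(\oZ_\pi)$. We apply to them the solution operator of ii) for $\oZ_\pi$. Since this operator is linear and continuous, we obtain functions of $y$ of the same type, with values in $\cD\cap\cA^1(\oZ_\pi)$.

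Let $u_\pi\in\cD\cap\cA^n$ be the extension of the resulting term. Near the interior of $\partial_\pi M$ only the potentials with $i\sim_\pi j$ are present, and derivatives along the collision plane raise the order. Hence $[\cL u_\pi]_{\pi,n}=[F]_{\pi,n}$. Moreover, $u_\pi$ has order at least $n+1$ at all finer faces, and it vanishes near incomparable ones. Subtracting $\cL u_\pi$ thus improves the order at $\pi$ and preserves the earlier improvements. After the last face, the error lies in $\cF^{n+1}$. This proves i), including the statement on $\ord_ou$.

{\it Proof of ii).} If $\cL u=0$ and $u\to0$ at infinity, then $|u|$ is subharmonic, so $u=0$. This gives uniqueness. For existence we may assume, by i), that $F$ is flat. A weak limit of $(\cL+\eta)^{-1}F$ as $\eta\downarrow0$ gives a solution with $|u|\le(-\Delta)^{-1}|F|\lesssim\sigma$. We claim that there are $u_j\in\cD\cap\cA^j$, with $\cL u_j$ flat, such that
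\begin{equation}\label{eq:rem}
r_n:=u-\sum_{j=1}^nu_j=O(\sigma^{n+1/2})\qquad\text{for all }n\ge0 .
\end{equation}

This is true for $n=0$. Assume it for some $n$, and let $\Sigma_R=\{R\le|\zeta|\le2R\}$. The potentials are concentrated near planes of codimension three, so their integral over $\Sigma_R$ is $O(R^{d-3})$. Since $\cL r_n$ is flat, the function $g=-\Delta r_n$ satisfies
\[
\int_{\Sigma_R}|g|\lesssim R^{d-2-\beta},\qquad\beta=n+\tfrac32 .
\]
By Liouville's theorem, $r_n$ is the Newtonian potential of $g$. The moments of $g$ of degree less than $\beta-(d-2)$ converge absolutely. For $\zeta\in\Sigma_R$ and $|\zeta'|\le R/2$, we expand $|\zeta-\zeta'|^{2-d}$ in $\zeta'$, keeping the terms of these degrees. On $|\zeta'|>R/2$ we estimate the kernel directly, after averaging over $\zeta$, and we bound the tails of the moments. Summing over dyadic shells gives
\[
\frac1{|\Sigma_R|}\int_{\Sigma_R}\Big|r_n-\sum_{d-2\le j\le n+1}h_j\Big|\lesssim R^{-\beta},
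\]
where $h_j$ is harmonic on $Z_{\pi_*}\setminus\{0\}$ and homogeneous of degree $-j$. We put $h_j=0$ for $j<d-2$. By (\ref{eq:rem}), $h_j=0$ for $j\le n$.

Let $\chi$ be smooth, zero near the origin and one near infinity. Then $\cL(\chi h_{n+1})\in\cF^{n+1}$, and this function vanishes near the face $o$. By i), there is $u_{n+1}\in\cD$ such that $\cL u_{n+1}$ is flat and $u_{n+1}-\chi h_{n+1}\in\rho_o\cA^{n+1}$. By (G2), the average of $\rho_o$ over $\Sigma_R$ is $O(R^{-1})$. So the average of $|r_{n+1}|$ over $\Sigma_R$ is $O(R^{-\beta})$. But $-\Delta|r_{n+1}|$ is bounded above by the modulus of a flat function. The mean value inequality on balls of radius $R/4$ therefore turns the averaged bound into a pointwise one. This is (\ref{eq:rem}) for $n+1$.

Let $\wt u$ be an asymptotic sum of the $u_j$, and let $r=u-\wt u$. Then $r$ decays faster than any power, and $\cL r$ is flat. On $O_\kappa$, the operator $\cL$ commutes with translations of the blocks of $\kappa$. We apply (\ref{eq:local}) successively to all derivatives of $r$ in these directions. At each step, the bound on the gradient supplies the local $L^1$ bound for the next derivative. It follows that $r\in\cD$ and that $r$ is flat. Thus $u\in\cD\cap\cA^1$.

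No step has increased $\ell$. A given order of the expansion receives contributions from finitely many steps. In each of them, the powers of the logarithms are controlled by those of the data; note that $h_{n+1}$ ranges over a finite dimensional space, so $u_{n+1}$ can be chosen linear in $h_{n+1}$. This proves the statement on $\nu$. Continuity follows from uniqueness and the closed graph theorem.
\end{proof}

Once the solution is known to lie in $\cA$, its precise orders follow from the maximum principle.

\begin{prop}\label{prop:uv}
For $F\in W\cT_k^{n,n-2}$ there is $u\in\cD\cap\cT_k^n$ such that $\big(1-\Delta+\sum_{i<j}v(x_{ij})\big)u-F$ is flat.
\end{prop}

\begin{proof}
We may take $n=0$. Proposition \ref{prop:few} i) gives $u\in\cD$ solving the equation up to a flat error. By Kato's inequality, $|u|\le(1-\Delta)^{-1}|F|+O(\eps^\infty)$. We insert (\ref{eq:tree}) in (\ref{eq:avg}).

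Since $\wt V\in L^3$, the average of $\eps^{-3}\wt V(\cdot/\eps)$ over a ball of radius $2\varrho$ is at most $C\varrho^{-1}(\eps+\varrho)^{-2}$. It vanishes unless the centre satisfies $|x_e|\lesssim\eps+\varrho$. Hence
\[
(1-\Delta)^{-1}|F|(x)\lesssim\eps^{k-1-\delta}\sum_T\int_0^1\frac{d\varrho}{\eps+\varrho}\prod_{e\in T}\frac1{\eps+\varrho+|x_e|}.
\]
Let $x=y+\eps z$, with $y\in Y_\pi$ regular. At most $k-|\pi|$ factors of the product are unbounded. So the right side is $O(\eps^{|\pi|-1-\delta})$, and $\ord_\pi u\ge|\pi|-1$.
\end{proof}

\subsection{Analysis of the Bogoliubov operator}

Let $s*_i$ denote convolution with $s$ in the variable $x_i$. We define
\[
\bB_k=-\Delta+B,\qquad B=8\pi a_0\sum_{i=1}^k(1+s*_i).
\]
By (\ref{eq:s}), $\bB_k$ acts on the range of $\sQ$ as the Fourier multiplier $\sum_i\omega(p_i)$. It is therefore invertible there, for every value of $a_0$.

\begin{prop}\label{prop:bog}
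If $F\in\cX_k^{-1}$ and $\sQ F=F$, then $\bB_k^{-1}F\in\cX_k^1$.
\end{prop}

\begin{proof}
We first show that $B$ preserves $\cX_k^0$. For $g\in\cX^0_k$, let $\wt g(x,y)$ be $s(x_i-y)$ times $g$, with $x_i$ replaced by $y$. We have $\wt g\in\cX^0_{k+1}$. Indeed, if $i$ is a singleton of $\pi$, the two factors have orders at least $0$ and $|\pi|-1-k$. Otherwise, they have orders at least $-1$ and $|\pi|-k$. So $\eps^k\wt g$ extends to an element of $\cT^0_{k+1}$. By Lemma \ref{lm:calc} iv), its integral over $y$ lies in $\cT^1_k$ and has leading term $\eps^k\,s*_ig$ at $o$. Hence $s*_ig\in\cX_k^0$.

Now let $G=(-\Delta)^{-1}$ and $b=\bB_k^{-1}F$. For every $l$,
\[
b=\sum_{j<l}(-GB)^jGF+(-GB)^lb .
\]
By Lemma \ref{lm:green} iii), each term of the sum lies in $\cX^1_k$. The distribution $b$ belongs to some Sobolev space, and $GB$ gains two derivatives. So the remainder lies in $C^m(\Lambda^k)$ for large $l$, and Lemma \ref{lm:calc} vi) gives $b\in\cA(X_k)$. The remainder is bounded and $|\pi|-k+1\le0$ for $\pi\neq o$. Therefore $b\in\cX_k^1$.
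\end{proof}

\subsection{Analysis of the residual}

In what follows, primes denote quantities associated with a second admissible sequence $t'$.

\begin{lemma}\label{lm:orders}
Let $t$ be admissible. Then $E$ is polyhomogeneous, $\cI\in\cT^0$ and $\cR\in W\cT^{0,-2}$. If $t'-t\in\cT^n$ with $n\ge0$, then $\cI'-\cI\in\cT^n$ and $\cR'-\cR\in W\cT^{n,n-2}$.
\end{lemma}

\begin{proof}
The function $v(y-y')\Gamma(y,y';x_I)$ lies in $W\cA$, and it vanishes near all faces where $y,y'$ belong to different blocks. At any other face $\pi$, suppose that the two factors of a summand of $\Xi$ meet $m_1$ and $m_2$ blocks. Both meet the block of $y,y'$, so $m_1+m_2\ge|\pi|+1$. Hence $\ord_\pi\Gamma\ge|\pi|-1$ and $\ord_\pi v\Gamma\ge|\pi|-3$. Lemma \ref{lm:calc} iv) and its proof give $\Theta,A,C\in\cA$, with
\[
\ord_\pi\Theta\geq|\pi|,\qquad\ord_\pi A\ge|\pi|,\qquad\ord_\pi C\ge|\pi|+1 .
\]
For $C_0$ this holds with $|\pi|=0$. A lower bound of the form $|\pi|+c$ is lowered by at most one under multiplication by $N$, and also under $\star$-multiplication by $\sK t$. By (\ref{eq:I}), $\cI\in\cT^0$. The claim for $\cR$ follows with Lemma \ref{lm:calc} iii).

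All terms are multilinear in $t$. Replacing one factor by $t'-t$ raises all orders by $n$, which gives the statement on differences.
\end{proof}

The same count shows that, up to terms of higher order at the face $o$,
\begin{equation}\label{eq:Ilead}
\cI\simeq NA-(\sK t)\star A+\tfrac12N^2C-N(\sK t)\star C+\tfrac12(\sK t)\star(\sK t)\star C ,
\end{equation}
and likewise for differences. The next lemma is the first of our two corrections.

\begin{lemma}\label{lm:short}
Let $t$ be admissible, $n\ge0$ and $k\ge1$. Suppose that $\cR\in W\cT^{n,n-2}$, and that $\cR_j\in W\cT_j^{n,n-1}$ for $2\le j\le k$. Then there is an admissible $t'$ with
\[
t'-t\in\cT^n,\qquad t'_j=t_j\quad\text{for }j\le k,\qquad\cR'\in W\cT^{n,n-1}.
\]
\end{lemma}

\begin{proof}
We start with two properties of the projections. Let $F\in W\cT_j^{n,m}$, where $n-2\le m\le n+1$. By (\ref{eq:push}), the function $p_lF$ of $j-1$ variables has order at least $|\pi|+n$ at $\pi=o$, and at least $|\pi|+m$ at every other $\pi$. Pulling back to $M_j$, we see that $p_l$ preserves $\cT_j^{n,m}$ and $W\cT_j^{n,m}$. The same then holds for $\sQ$. These operators also preserve $\cD$.

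Next, let $u\in\cT^n_j$ and $\mathbf v=\sum_{i<l}v(x_{il})$. The projection $p_l$ commutes with the potentials that do not involve $x_l$. By (\ref{eq:push}), $p_l(v(x_{il})u)\in\cT_j^n$. On faces where $l$ is not a singleton, $p_lu$ has order at least $|\pi|+n$. So $v(x_{il})p_lu\in W\cT_j^{n,n-1}$. Commuting the factors $q_l$ one by one, we obtain
\begin{equation}\label{eq:comm}
[\sQ,\mathbf v]u\in W\cT_j^{n,n-1}.
\end{equation}

We now correct $t_j$ for $j=k+1,k+2,\dots$ in turn. Let $u$ be the real function given by Proposition \ref{prop:uv} for the current residual $F=\cR_j$, and replace $t_j$ by $t_j-\sQ u$. Since $\sQ\cR_j=\cR_j$, we have
\[
(-\Delta+\mathbf v)\sQ u=\cR_j-\sQ u-[\sQ,\mathbf v]u
\]
up to a flat function. The changes of $\cI$ and of the term with $\lambda$ lie in $\cT^n$. By (\ref{eq:comm}), the new $\cR_j$ is therefore in $W\cT_j^{n,n-1}$. Residuals with smaller index change only through $\cI$. Those with larger index remain in $W\cT^{n,n-2}$, by Lemma \ref{lm:orders}. Each residual is affected by finitely many steps, so the lemma follows.
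\end{proof}

After this correction, the potential enters the leading part of $\Theta$ only through $a_0$.

\begin{lemma}\label{lm:eff}
Let $t,t'$ be admissible, $t'-t\in\cT^n$ and $\cR,\cR'\in W\cT^{n,n-1}$. Then, for distinct points $y,x_I$,
\begin{equation}\label{eq:eff}
(\Theta'-\Theta)(y;x_I)=8\pi a_0\eps\,(\Xi'-\Xi)(y,y;x_I)+O(\eps^{|I|+n+2-\delta}).
\end{equation}
If $t$ is admissible and $\cR\in W\cT^{0,-1}$, the same holds with $n=0$ for $\Theta,\Xi$ in place of the differences.
\end{lemma}

\begin{proof}
Let $j=|I|+2$ and $m=|I|+n$. Consider the face of $M_j$ whose only non-trivial block is $\{y,y'\}$, with inner variable $\zeta=(y-y')/\eps$. There $t'_j-t_j$ and $\Xi'-\Xi$ have order at least $m$. Let $g(\zeta)$ and $\xi$ be their terms of order $m$.

No factor in $\Xi$ contains both $y$ and $y'$. Hence $\xi$ does not depend on $\zeta$, and it is the leading term of $(\Xi'-\Xi)(y,y;x_I)$. Since $\ord_o(t'_j-t_j)\ge m+1$, Lemma \ref{lm:calc} i) gives $g(\zeta)\to0$ as $|\zeta|\to\infty$.

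At this face, $\cR'_j-\cR_j$ has order at least $m-1$, while $\cI'_j-\cI_j$ and the term with $\lambda$ have order at least $m$. The terms of order $m-2$ in (\ref{eq:R}) therefore satisfy
\[
-2\Delta_\zeta g+V(g+\xi)=0 .
\]
By (\ref{eq:scat}), the unique decaying solution is $g=-w\xi$. The leading term of $\Theta'-\Theta$ is then $\eps\int V(g+\xi)\,d\zeta=8\pi a_0\eps\,\xi$. The proof of the last statement is the same.
\end{proof}

\subsection{Proof of Proposition \ref{prop:main}}

The statements on general admissible sequences are contained in Lemma \ref{lm:orders}. It remains to construct $t$. Below, $\simeq$ denotes equality of the leading terms at the face $o$. The term $\lambda kt_k$ never contributes to them.

{\it Step 1: the pair function.} Let $\chi$ be a smooth radial cutoff, supported in $|x|<1/4$ and equal to one near zero. Let $\theta$ be smooth and radial, zero near the origin and one for $|\zeta|\ge1$. We define
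\[
\begin{split}
\wt s(x)&=s_0+\theta(x/\eps)\big(s(x)+a_0\chi(x)|x|^{-1}-s_0\big),\\
t_2(x_1,x_2)&=\big(1-\chi(x_{12})w(x_{12}/\eps)\big)\big(1+\eps\wt s(x_{12})\big)-1-c_\eps,
\end{split}
\]
where the constant $c_\eps$ makes the mean zero. We have $\int s=0$, so $c_\eps$ has order at least two by Lemma \ref{lm:calc} iv). Since $-2\Delta w=Vf$ and $|\nabla w|\lesssim|\cdot|^{-2}*V$, we find $t_2\in\cD\cap\cT_2^0$. Moreover, $t_2\simeq\eps s$, and $\eps^{-1}t_2\to s$ in $L^2$ by dominated convergence. At the other face of $M_2$, (\ref{eq:s0}) gives
\begin{equation}\label{eq:inner}
1+t_2=(1+\eps s_0)f(\zeta_{12})+\text{terms of order at least two}.
\end{equation}
By (\ref{eq:scat}), any admissible sequence with this $t_2$ has $\cR_2\in W\cT_2^{0,0}$. We start with $t_j=0$ for $j\ge3$ and apply Lemma \ref{lm:short} with $n=0$, $k=2$. We obtain an admissible $t$ with $\cR\in W\cT^{0,-1}$.

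By Lemma \ref{lm:eff} and Lemma \ref{lm:calc} iv), and since $t_2,t_3$ have mean zero,
\[
A_1\simeq C_0\simeq8\pi a_0\eps,\qquad A_2\simeq32\pi a_0\eps^2s,\qquad C_2\simeq16\pi a_0\eps^3\,s*s,
\]
while $C_1$ has no term of order two. Inserting this in (\ref{eq:Ilead}), we get
\[
[\cR_2]_{o,1}=\eps\big(-2\Delta s+8\pi a_0(2s+s*s-1)\big)(x_{12}).
\]
By (\ref{eq:s}), the distribution in brackets is $-8\pi a_0$ times the Dirac measure at zero. It vanishes for $x_{12}\ne0$. Hence $\cR_2\in W\cT_2^{1,0}$.

All later changes of $t_2$ will lie in $\cT_2^1$. So the relations $t_2\simeq\eps s$ and $C_0\simeq8\pi a_0\eps$ will remain true.

{\it Step 2: the correction at the face $o$.} Let $n\ge0$ and $k\ge2$, with $(n,k)\ne(0,2)$. Suppose that
\begin{equation}\label{eq:state}
\cR\in W\cT^{n,n-1},\qquad\cR_j\in W\cT_j^{n+1,n-1}\quad\text{for }2\le j<k .
\end{equation}
We construct an admissible $t'$, with $t'-t\in\cT^n$ and $t'_j=t_j$ for $j<k$, which satisfies (\ref{eq:state}) with $k+1$ in place of $k$.

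The coefficients of $[\cR_k]_{o,k-1+n}$ lie in $\cX_k^{-1}$. By Lemma \ref{lm:id} and Lemma \ref{lm:calc} iv), they are in the range of $\sQ$. By Proposition \ref{prop:bog}, the coefficients of
\[
b=-\bB_k^{-1}[\cR_k]_{o,k-1+n}
\]
lie in $\cX^1_k$. We extend $b$ to $M_k$, apply $\sQ$, and add the result to $t_k$. This correction lies in $\cD\cap\cT_k^{n,n+1}$, and its leading term at $o$ is still $b$. Its image under $-\Delta+\mathbf v$ lies in $W\cT_k^{n,n-1}$. By Lemma \ref{lm:orders}, the assumptions of Lemma \ref{lm:short} are satisfied. That lemma adjusts the $t_j$ with $j>k$, and it produces $t'$ with $\cR'\in W\cT^{n,n-1}$.

We compute the leading terms of $\cR'_j-\cR_j$ at $o$, for $j\le k$. If $|I|\le k-2$, then $\Xi'=\Xi$. So, by (\ref{eq:eff}), $\Theta'-\Theta$ has no term of order $|I|+n+1$. In the next two cases, (\ref{eq:eff}) gives
\[
(\Theta'-\Theta)(y;x_I)\simeq16\pi a_0\eps\times\begin{cases}b(y,x_I),&|I|=k-1,\\[1mm]
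(t'_{k+1}-t_{k+1})(y,x_I)+\eps\sum_{i\in I}s(y-x_i)\,b(y,x_{I\setminus i}),&|I|=k.\end{cases}
\]
Terms quadratic in $t'-t$ occur here only for $k=2$. They are of higher order, because $n\ge1$ in that case.

Both $b$ and $t'_{k+1}-t_{k+1}$ have mean zero in $y$. By Lemma \ref{lm:calc} iv), we may integrate the leading terms. Hence the leading terms of $A'_j-A_j$ and $C'_j-C_j$ vanish for $j<k$, and
\[
A'_k-A_k\simeq16\pi a_0\eps\,kb,\qquad C'_k-C_k\simeq16\pi a_0\eps^2\sum_{i=1}^ks*_ib .
\]
Since $A_0=0$, the change of $\sK t$ enters the components $j\le k$ of (\ref{eq:Ilead}) only through the term $-Nkt_kC_0$, for $j=k$. We conclude that $[\cR'_j-\cR_j]_{o,j-1+n}=0$ for $j<k$, and that
\[
[\cR'_k-\cR_k]_{o,k-1+n}=-\Delta b+16\pi a_0kb+8\pi a_0\sum_{i=1}^ks*_ib-8\pi a_0kb=\bB_kb .
\]
By the choice of $b$, $[\cR'_k]_{o,k-1+n}=0$. This is (\ref{eq:state}) for $k+1$.

{\it Step 3: iteration.} Step 1 gives (\ref{eq:state}) with $n=0$ and $k=3$. We apply Step 2 for $k=3,4,\dots$. Each $t_j$ is changed only finitely often. We therefore obtain an admissible sequence with $\cR\in W\cT^{1,-1}$. It has the same $t_2$ as in Step 1, so $\cR_2\in W\cT_2^{1,0}$.

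Suppose now that $\cR\in W\cT^{n,n-2}$ for some $n\ge1$. We apply Lemma \ref{lm:short}, with $k=2$ if $n=1$ and with $k=1$ otherwise. Then we apply Step 2 for $k=2,3,\dots$. The result is an admissible sequence with $\cR\in W\cT^{n+1,n-1}$. By induction we reach every $n$.

For $n=1$, the function $t_2$ is changed only in Step 2, by an element of $\cT_2^{1,2}$. For $n\ge2$ its changes lie in $\cT_2^2$. By (\ref{eq:L2}), the convergence $\eps^{-1}t_2\to s$ in $L^2$ persists. The expansion (\ref{eq:inner}) persists as well. Inserting it in (\ref{eq:I}), we find
\[
E=\tfrac12N(N-1)\big(8\pi a_0\eps(1+\eps s_0)+O(\eps^{3-\delta})\big)=4\pi a_0(N-1+s_0)+o(1).
\]
This proves Proposition \ref{prop:main}. \qed

\end{document}
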